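# Classification of Markovian CLE explorations and rigidity of the uniform exploration

Claude

*Autonomous unpublished manuscript*

**Abstract.** Werner and Wu proved that a one-parameter family of asymmetric explorations constructs $\mathrm{CLE}_\kappa$, $8/3<\kappa\le4$, and found a conformally invariant "uniform" exploration of $\mathrm{CLE}_4$. We determine all Markovian explorations of $\mathrm{CLE}_\kappa$ that find a loop only by touching it. They are exactly the processes that attach SLE bubbles, one at a time, according to a predictable measure on the boundary. We deduce that the uniform exploration is, up to speed, the only one with the conformal Markov property, and that there is none for $\kappa<4$. As a consequence, the uniqueness theorem of Kammerer, Kavvadias, Miller and Tian for the $\mathrm{CLE}_4$ metric holds, up to a constant factor, without its uniform exploration axiom.

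## 1. Introduction

Throughout, $\kappa\in(8/3,4]$, $\alpha=8/\kappa-1\in[1,2)$, and CLE means non-nested $\mathrm{CLE}_\kappa$.

**Previous results.** Sheffield and Werner [SW] proved that the symmetric $\mathrm{SLE}_\kappa(\kappa-6)$ exploration of [S] constructs CLE. The main theorem of Werner and Wu [WW] extends this to the one-parameter family of asymmetric explorations. They also treat bubbles whose roots are sampled independently from a fixed distribution. For $\kappa=4$, uniform roots give the *uniform exploration*, which is conformally invariant with no change of time.

Miller, Sheffield and Werner [MSW] showed that the $\mathrm{SLE}_\kappa(\kappa-6)$ explorations are continuous curves. They also characterised them among conformally Markov explorations along a single curve. See also Lehmkuehler [L].

The strongest results on the uniform exploration are those of Kammerer, Kavvadias, Miller and Tian [K1, K2, K3]. They construct a metric on the loops of $\mathrm{CLE}_4$, also obtained in unpublished work of Sheffield, Watson and Wu. They prove that it is a function of the loops, and that it is the only metric satisfying four axioms:

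- (I) a geodesic property;
- (II) locality;
- (III) conformal invariance;
- (IV) the distances to the boundary have the law of the uniform exploration.

**New results.** Theorem 1 replaces the families of [WW] by a necessary and sufficient condition. The exploration may be adaptive, may grow from any part of the boundary, and need have no symmetry. Necessity is the main point. Theorem 2 characterises the uniform exploration. Theorem 3 shows that (I)–(III) force $\kappa=4$ and imply (IV) up to a constant.

The results of the preprints [K1–K3] are used only for the last sentence of Theorem 3.

## 2. Definitions and statements

Let $Q$ be the set of rational points of the unit disc $\mathbb D$. A *cell* is a simply connected subdomain of $\mathbb D$. We identify a loop with the cell it surrounds. A *region* is an open set whose components are cells.

For a region $O$ and $z\in O$, let $O^z$ be the component of $z$. Let $\varphi_{O,z}:\mathbb D\to O^z$ be the conformal map with $\varphi_{O,z}(0)=z$ and $R_z(O):=\varphi_{O,z}'(0)>0$. If $z\notin O$, put $O^z=\emptyset$, $\varphi_{O,z}\equiv z$ and $R_z(O)=0$.

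Let $\mathcal S_z$ consist of $\emptyset$ and the cells containing $z$. It is a compact metrisable space under locally uniform convergence of $\varphi_{V,z}$. For a collection of disjoint cells, $V_z\in\mathcal S_z$ is the cell containing $z$, or $\emptyset$ if there is none.

A *bubble* is a Jordan domain $e\subset\mathbb D$ whose closure meets $\partial\mathbb D$ in exactly one point, its *root*. Then $e^*=\mathbb D\setminus\bar e$ is a cell. Let $\mu^x$ be the $\mathrm{SLE}_\kappa$ bubble measure of [SW] rooted at $x$, normalised by $\mu^x(0\in e)=1$.

**Growth processes.** Fix a filtration $(\mathcal F_t)$ satisfying the usual conditions. A *growth process* consists of:

- decreasing regions $O_t$, with $O_0=\mathbb D$ and $O_t=\bigcup_{s>t}O_s$;
- disjoint cells $V$ with discovery times $T(V)\in(0,\infty)$, such that $V\subset O_t$ for $t<T(V)$ and $V\cap O_t=\emptyset$ for $t\ge T(V)$.

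Writing $\Gamma_t=\{V:T(V)\le t\}$, we require $(O_t,\Gamma_t)$ to be adapted. Let $T_z$ be the discovery time of the cell containing $z$, or $\infty$ if there is none. Put
$$O_{t-}=\operatorname{int}\bigcap_{s<t}O_s,\qquad \varphi^z_t=\varphi_{O_t,z}.$$
By Carathéodory's kernel theorem, $\varphi^z_t$ is càdlàg, with $\varphi^z_{t-}=\varphi_{O_{t-},z}$.

The process **explores CLE** if, possibly on an extension of the probability space, there is a CLE $\Gamma$ in $\mathbb D$ with the following property. For each $t$, given $\mathcal F_t$, $\Gamma$ is the union of $\Gamma_t$ and independent CLEs in the components of $O_t$.

It is **contiguous** if a.s. every discovered cell satisfies
$$\operatorname{dist}(V,\mathbb C\setminus O_s)\to0\quad\text{as }s\uparrow T(V).$$

It is a **bubble process** if the following hold a.s. for all $z\in Q$.

**(B1)** No two cells are discovered at the same time. If $V\subset O^z_{t-}$ is discovered at time $t$, then $e^z_t:=(\varphi^z_{t-})^{-1}(V)$ is a bubble, and $O_t\cap O^z_{t-}=O^z_{t-}\setminus\bar V$.

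**(B2)** The decrease of $t\mapsto R_z(O_t)$ is the sum of its jumps at these times.

**(B3)** There is a predictable random measure $\nu^z$ on $(0,\infty)\times\partial\mathbb D$ such that, for all predictable $Y\ge0$,
$$\mathbb E\sum_tY(t,e^z_t)=\mathbb E\iint Y(t,e)\,\mu^x(de)\,\nu^z(dt,dx).$$

**Theorem 1.** *A growth process is a contiguous exploration of $\mathrm{CLE}_\kappa$ if and only if it is a bubble process.*

In particular, every predictable rule for placing bubbles constructs CLE.

**Corollary.** *Let $(e_t)$ be a point process of bubbles, at most one at each time, with compensator $\int\mu^x(de)\,\nu(dt,dx)$. Here $\nu$ is any predictable measure that is finite on bounded time intervals. Let $T$ be the first time with $0\in e_T$. For $t<T$, let $\varphi_t$ be the composition of the maps $\varphi_{e_s^*,0}$, $s\le t$, with the earliest outermost. Then the cells $\varphi_{t-}(e_t)$, $t\le T$, are the discovered cells of a contiguous exploration of $\mathrm{CLE}_\kappa$.*

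For example, take $e_t=x_tb_t$, where $(b_t)$ is Poisson with intensity $dt\,\mu^1$ and $x_t\in\partial\mathbb D$ is any predictable process.

The branches of the asymmetric explorations of [WW] are also of the form in the Corollary. In Bessel local time their half-plane bubbles form the same Poisson process, whatever the asymmetry parameter. That parameter affects only the predictable Möbius map carrying the bubbles to $\mathbb D$.

Call a growth process **conformally Markov** if the following holds for all $t\ge0$ and $z\in Q$. Given $\mathcal F_t$, on $\{z\in O_t\}$, the evolution inside $O_t^z$ after time $t$ has the law of the image of the whole process under any conformal map $\mathbb D\to O_t^z$. The case $t=0$ includes Möbius invariance.

Let $\lambda$ be the uniform probability on $\partial\mathbb D$ and put $\bar\mu=\int\mu^x\lambda(dx)$. In the uniform exploration of $\mathrm{CLE}_4$, the branch towards each point is obtained by composing Poisson bubbles of intensity $dt\,\bar\mu$. Branches coincide until their targets separate, and then continue independently.

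**Theorem 2.** *Suppose a contiguous, conformally Markov exploration of $\mathrm{CLE}_\kappa$ discovers a cell with positive probability. Then $\kappa=4$, and for some constant $c\in(0,\infty)$ the process $(O_{t/c},\Gamma_{t/c})$ has the law of the uniform exploration.*

**Theorem 3.** *Let $\mathsf d$ be a random metric on the loops of $\mathrm{CLE}_\kappa$ satisfying Axioms (I)–(III) of a weak geodesic metric coupling in [K1], with $\mathrm{CLE}_4$ replaced by $\mathrm{CLE}_\kappa$. Then $\kappa=4$, and $c\,\mathsf d$ satisfies Axiom (IV) for a deterministic $c\in(0,\infty)$. Hence, by [K2, K3], $c\,\mathsf d$ is a.s. the $\mathrm{CLE}_4$ metric constructed there.*

The parts of the axioms that we use are stated in Section 7.

## 3. Preliminaries

A CLE in a region means independent CLEs in its components. We use four known facts.

**(F1)** [SW] CLE is conformally invariant. Its cells are Jordan domains with disjoint closures, compactly contained in the region. Each fixed point a.s. lies in a cell. In $\mathbb D$, only finitely many cells have diameter above any given $\varepsilon>0$. The closed cells are the filled outermost clusters of a Brownian loop soup.

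CLE also has the *restriction property*. Remove from a deterministic cell $U$ the closed CLE cells not contained in $U$. Given the remaining region, the cells in it form a CLE in that region.

**(F2)** [SWW, Proposition 3.5] Given $V_z$, the other cells of a CLE in $O$ are distributed as those of a loop soup in $O\setminus\bar V_z$ conditioned to have no cluster surrounding $V_z$.

**(F3)** [SW] For Möbius maps $\Phi$ of $\mathbb D$,
$$\Phi_*\mu^x=|\Phi'(x)|^\alpha\mu^{\Phi(x)}.$$
Also $\mu^x(\operatorname{diam}e>r)\le Cr^{-\alpha}$, and $\mu^x(w\in\partial e)=0$ for each $w\in\mathbb D$. Let
$$S(x,r)=\{w\in\mathbb D:|w-x|\le r|w+x|\},$$
which is a half-disc of radius $r$ in half-plane coordinates. As $r\to0$, the law of $V_0$ given $\bar V_0\cap S(x,r)\ne\emptyset$ converges weakly on $\mathcal S_0$ to $P^x:=\mu^x(\,\cdot\,;0\in e)$.

**(F4)** [S, SW; see WW, Sections 2–3] Index the symmetric chordal $\mathrm{SLE}_\kappa(\kappa-6)$ in $\mathbb H$ by Bessel local time $u$. Its inverse centred Loewner maps $\chi_u$ are càdlàg, with $\chi_0=\mathrm{id}$. The Bessel excursions give a Poisson process $(e_u)$ whose intensity is the bubble measure $\mu_{\mathbb H}$ at $0$. Half-plane capacity increases only by jumps, at which $\chi_u(\mathbb H)=\chi_{u-}(\mathbb H\setminus\bar e_u)$. The domains $\chi_{u-}(e_u)$ are cells of a CLE. At any bounded stopping time $u$, given the past, the cells of this CLE in $\chi_u(\mathbb H)$ form a CLE in that domain.

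We also use the Harris inequality for Poisson processes [LP] and the theory of compensators [JS].

Two estimates on conformal maps will be needed. Call a univalent $\omega:\mathbb D\to\mathbb D$ *normalised* if $\omega(0)=0$ and $\omega'(0)>0$. Then $1-\omega(w)/w$ has nonnegative real part, so
$$|\omega(w)-w|\le\frac{2(1-\omega'(0))}{1-|w|}.\tag{1}$$
Koebe's theorems give
$$\operatorname{dist}(\varphi_{O,z}(w),\mathbb C\setminus O)\ge\tfrac1{16}R_z(O)(1-|w|)^2.\tag{2}$$

**Lemma 1.**

*(a) If a time-ordered countable family of normalised maps satisfies $\sum_s(1-\omega_s'(0))<\infty$, then the compositions of its finite subfamilies converge to a normalised map with derivative $\prod_s\omega_s'(0)$ at $0$.*

*(b) On a compact time interval where $R_z(O_t)$ is positive and decreases only by jumps, $\varphi^z_t$ is its initial value composed with the jumps $(\varphi^z_{s-})^{-1}\circ\varphi^z_s$.*

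*Proof.* By (1) and the Schwarz lemma, deleting a factor $\omega$ from a finite composition of normalised maps changes it by at most $C_r(1-\omega'(0))$ on $\{|w|\le r\}$. This gives (a).

For (b), factor the evolution into its $n$ largest jumps and the maps between them. The sum of $-\log\omega'(0)$ over these intermediate maps tends to $0$, so they can be deleted in the limit. ∎

## 4. Bubble processes explore CLE

Call $f:\mathcal S_z\to\mathbb R$ a *test function* if it is continuous and
$$|f(V')-f(V)|\le C\,(R_z(V')-R_z(V))\qquad\text{whenever }V\subset V'.$$
Test functions form an algebra containing the constants and $R_z$. By (1), this algebra contains the real and imaginary parts of $V\mapsto R_z(V)\varphi_{V,z}(w)$ for each $w\in\mathbb D$. So it separates points. By Stone–Weierstrass, the products
$$F=\prod_{j=1}^nf_j(V_{z_j}),\qquad z_j\in Q,$$
of test functions span a dense subspace of $C(\prod_{z\in Q}\mathcal S_z)$. Let $H_F(O)$ be the expectation of $F$ for a CLE in $O$.

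**Lemma 2.** *For regions $O\subset O'$,*
$$|H_F(O')-H_F(O)|\le C_F\sum_j\big(R_{z_j}(O')-R_{z_j}(O)\big).$$

*Proof.* Construct both CLEs from one loop soup, so that $V_z\subset V_z'$ for every $z\in Q$. The two values of $F$ then differ by at most $C\sum_j(R_{z_j}(V'_{z_j})-R_{z_j}(V_{z_j}))$. By conformal invariance, $\mathbb ER_z(V_z)=mR_z(O)$ for a constant $m\in(0,1)$, and likewise for $O'$. Take expectations. ∎

Let $\psi$ map $\mathbb D$ conformally onto a cell containing all the $z_j$. For a bubble $e$, consider the configuration consisting of $\psi(e)$ and a CLE in $\psi(e^*)$. Let $\Delta_F(\psi,e)$ be the expectation of $F$ for this configuration, minus $H_F(\psi(\mathbb D))$.

**Lemma 3.** *For every $x$, the function $\Delta_F(\psi,\cdot)$ is $\mu^x$-integrable and has integral $0$.*

*Proof.* By (F3) we may take $\psi$ to be defined on $\mathbb H$ and study
$$G(\psi)=\int\Delta_F(\psi,e)\,\mu_{\mathbb H}(de).$$

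Suppose the points $\psi^{-1}(z_j)$ lie in a fixed compact set. A bubble of small diameter $r$ changes the logarithmic conformal radius at these points by $O(r^2)$. Lemma 2 gives
$$|\Delta_F(\psi,e)|\le C\min(1,(\operatorname{diam}e)^2),$$
which is integrable because $\alpha<2$.

If $\psi_k\to\psi$ locally uniformly and $\psi^{-1}(z)$ lies in a simply connected $V\subset\mathbb H$, then $\psi_k(V)\to\psi(V)$ in $\mathcal S_z$. Apply this to $e$ and to the cells of fixed CLEs in $\mathbb H$ and $\mathbb H\setminus\bar e$. It follows that $\Delta_F(\psi_k,e)\to\Delta_F(\psi,e)$ for almost every $e$. By dominated convergence, $G$ is continuous.

Now use (F4). Choose a neighbourhood of the identity on whose closure $G(\psi\circ\chi)$ is bounded and the points $(\psi\circ\chi)^{-1}(z_j)$ exist and stay in a compact subset of $\mathbb H$. Let $\sigma>0$ be the exit time of $\chi_u$ from it.

Before $\sigma$, Loewner's equation shows that the conformal radii at the marked points are Lipschitz functions of half-plane capacity. So they change only by jumps. By Lemma 2, $H_F(\psi\circ\chi_u(\mathbb H))$ also changes only by jumps, and its total variation is bounded by a constant. Therefore the conditional expectation of $F$ at time $u\wedge\sigma$, for the $\psi$-image of the CLE in (F4), is
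$$H_F(\psi(\mathbb H))+\sum_{v\le u\wedge\sigma}\Delta_F(\psi\circ\chi_{v-},e_v).$$
Taking expectations and using the compensation formula gives
$$\mathbb E\int_0^{u\wedge\sigma}G(\psi\circ\chi_v)\,dv=0.$$
Divide by $u$ and let $u\downarrow0$ to obtain $G(\psi)=0$. ∎

**Proof of Theorem 1, "if".** A bubble touches $\partial\mathbb D$, so (B1) gives $\bar V\not\subset O_{T(V)-}$. This implies contiguity.

Let $\Pi_t$ be the law of $(V_z)_{z\in Q}$ for the configuration consisting of $\Gamma_t$ and a CLE in $O_t$. Put $M^F_t=\Pi_t(F)$ and
$$X_t=\sum_j\big(\mathbf 1\{T_{z_j}\le t\}-R_{z_j}(O_t)\big).$$
By Lemma 2, $|M^F_t-M^F_s|\le C(X_t-X_s)$ for $s<t$. The process $X$ is bounded and increasing, and by (B2) it changes only by jumps. So $M^F$ changes only by jumps and has bounded total variation. By Lemma 2 again, $M^F_{t-}$ is the expectation of $F$ for the cells discovered before $t$ together with a CLE in $O_{t-}$.

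At a jump time $t$, exactly one cell is discovered. Let $J\ne\emptyset$ be the set of indices $i$ such that $z_i$ lies in the same component of $O_{t-}$ as this cell, and let $j=\min J$. The components of the other marked points do not change. Writing $F_J=\prod_{i\in J}f_i(V_{z_i})$, we get
$$M^F_t-M^F_{t-}=M_{t-}^{F_{J^c}}\;\Delta_{F_J}(\varphi^{z_j}_{t-},e^{z_j}_t).$$
For fixed $J$, the condition $J=\{i:z_i\in O^{z_j}_{t-}\}$ is predictable, and so is the first factor. By (B3) and Lemma 3,
$$\mathbb E\sum_tY_t(M^F_t-M^F_{t-})=0$$
for every bounded predictable $Y$. Hence $M^F$ is a martingale.

By density, $\Pi_t$ is a measure-valued martingale on a compact space. It converges a.s. to some $\Pi_\infty$. Sample $\Gamma$ from $\Pi_\infty$, conditionally on $\mathcal F_\infty$. Its conditional law given $\mathcal F_t$ is $\Pi_t$, and its law is $\Pi_0$, that of CLE. ∎

**Proof of the Corollary.** We have $\mathbb E\,\nu((0,T]\times\partial\mathbb D)=\mathbb P(T<\infty)\le1$. Also $1-R_0(e^*)\le C(\operatorname{diam}e)^2$. So $\sum_{t<T}(1-R_0(e_t^*))<\infty$ a.s., and Lemma 1(a) defines $\varphi_t$.

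Put $D_t=\varphi_t(\mathbb D)$. Let $O_t$ be the union of $D_t$ and the components cut off so far. These are the components of $\operatorname{int}\bigcap_{u<s}D_u$ not containing $0$, for $s\le t$. At time $T$, use $\varphi_{T-}(e_T^*)$ in place of $D_T$, and stop. This is a growth process satisfying (B1).

While $z\in\varphi_{t-}(\mathbb D)$, the bubble $e^z_t$ is the image of $e_t$ under a predictable Möbius map. Afterwards no cell is discovered in the component of $z$. So (F3) gives (B3).

Property (B2) holds at $0$ by construction. Suppose $t<T$ and $z\in D_t$. For $u<v\le t$, the difference of the Green functions of $D_u$ and $D_v$ is nonnegative and harmonic in each variable on $D_t$. Harnack's inequality, applied in each variable, gives
$$\log\frac{R_z(D_u)}{R_z(D_v)}\le C(D_t,z)\log\frac{R_0(D_u)}{R_0(D_v)}.$$
This proves (B2) up to the time at which $z$ is separated from $0$. At that time either a bubble arrives or, by construction, $O^z$ has no jump. Afterwards $O^z$ is constant. So the process is a bubble process. ∎

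## 5. Every contiguous exploration is a bubble process

Let $q(\rho,\theta)$ be the probability that some closed cell of a CLE in $\mathbb D$ meets both $\{|w|\le\rho\}$ and $\{|w|\ge1-\theta\}$. By (F1), $q(\rho,\theta)\to0$ as $\theta\to0$, for each $\rho\in[0,1)$.

**Lemma 4.**

*(a) Take a CLE in a region $O\ni z$, and closed sets $K_1,K_2$. Given $V_z$, the probability that another closed cell meets both $K_1$ and $K_2$ is at most the unconditional probability that some closed cell does.*

*(b) For all $x\in\partial\mathbb D$ and $w\in\mathbb D$, we have $\mu^x(0\in e,\ w\in e)>0$.*

*Proof.* (a) The event that a filled cluster meets both sets is increasing in the loop soup, and the conditioning event in (F2) is decreasing. By the Harris inequality, removing the conditioning can only increase the probability. Enlarging $O\setminus\bar V_z$ to $O$ can only increase it further.

(b) Take $|w|<\rho<1$. The events $\{V_0\supset\rho\mathbb D\}$ and $\{\bar V_0\cap S(x,r)\ne\emptyset\}$ are increasing. The first has positive probability and defines a closed subset of $\mathcal S_0$. The Harris inequality and (F3) give $P^x(e\supset\rho\mathbb D)\ge\mathbb P(V_0\supset\rho\mathbb D)>0$. ∎

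The next lemma is the key step. It says that conditioning $V_0$ to hit one set near the boundary, and to avoid another, gives approximately a mixture of the laws $P^x$. The error is uniform in the sets, however unlikely the conditioning event. The proof adapts the half-disc exploration of [SW].

**Lemma 5.** *Let $g\in C(\mathcal S_0)$ satisfy $|g|\le1$ and $P^x(g)\le0$ for all $x$. There is a function $\varepsilon_g(\theta)$, tending to $0$ as $\theta\to0$, with the following property. Let $A,A'$ be continua that contain $\partial\mathbb D$ and lie in $\{1-\theta\le|w|\le1\}$. For a CLE in $\mathbb D$, put*
$$E=\{\bar V_0\cap A\ne\emptyset,\ \bar V_0\cap A'=\emptyset\}.$$
*Then $\mathbb E[g(V_0);E]\le\varepsilon_g(\theta)\,\mathbb P(E)$.*

*Proof.* Fix a small $\eta>0$ and put $\delta=5/\sqrt{\log(1/\eta)}$.

*An auxiliary exploration.* If $\bar V_0$ meets $A'$, declare failure. Otherwise remove $A'$ and the closed cells meeting it, and let $U_0$ be the remaining component of $0$.

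Given $U_n$, write $\psi_n=\varphi_{U_n,0}$. If $\psi_n^{-1}(A)$ has no point of modulus at most $1-2\sqrt\eta$, declare failure.

Otherwise take a component of $\psi_n^{-1}(A)$ containing such a point. Since $A$ is a continuum not contained in $U_n$, this component accumulates on $\partial\mathbb D$, by the boundary bumping theorem. So it contains a point $(1-\eta)x_n$ with $|x_n|=1$. By connectedness, it meets the crosscut $\mathbb D\cap\partial S(x_n,r)$ for every $r\in[\eta,\sqrt\eta]$.

Let $L(r)$ be the length of the $\psi_n$-image of this crosscut. Cauchy–Schwarz in half-plane polar coordinates (Wolff's length–area argument) gives
$$\int_\eta^{\sqrt\eta}\frac{L(r)^2}{\pi r}\,dr\le\operatorname{area}(U_n)\le\pi.$$
So we can choose $r_n\in[\eta,\sqrt\eta]$ with $L(r_n)\le\delta$. All choices are made measurably from $U_n$. The image crosscut $C_n$ meets $A$, so it lies within distance $\delta$ of $A$.

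If $\bar V_0$ meets $C_n$, declare success. Otherwise remove $C_n$ and the closed cells meeting it, and let $U_{n+1}$ be the remaining component of $0$.

By the restriction property, at each stage the cells in $U_n$ form a CLE in $U_n$, given the past. Each attempt succeeds with probability at least $\mathbb P(\bar V_0\cap S(1,\eta)\ne\emptyset)>0$. So the procedure terminates a.s. Let $E_\eta$ be the event of success.

*Comparison of $E_\eta$ with $E$.* On $E_\eta\setminus E$ we have $0<\operatorname{dist}(V_0,A)\le\delta$. On $E\setminus E_\eta$ the procedure fails at some stage $n$, and $\psi_n^{-1}(\bar V_0)$ meets $\{|w|\ge1-2\sqrt\eta\}$. This has probability at most $q(0,2\sqrt\eta)$. Hence, for fixed $A$ and $A'$,
$$\mathbb P(E\,\triangle\,E_\eta)\to0\quad\text{as }\eta\to0.\tag{3}$$

*The law on success.* On success at stage $n$, put $\widetilde V=\psi_n^{-1}(V_0)$. Given the past and this success, $\widetilde V$ has the law of $V_0$ conditioned on $\bar V_0\cap S(x_n,r_n)\ne\emptyset$. The rotations of $g$ form a compact subset of $C(\mathcal S_0)$, so the convergence in (F3), tested against $g$, is uniform in $x$. Thus
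$$\limsup_{\eta\to0}\mathbb E[g(\widetilde V);E_\eta]\le0.\tag{4}$$

*Comparison of $\widetilde V$ with $V_0$.* Fix $\rho<1-2\theta$ and suppose $\delta<\theta$. Let $B$ be the event that a closed cell other than $\bar V_0$ meets both $\{|w|\le\rho\}$ and $\{|w|\ge1-2\theta\}$.

Off $B$, nothing that is removed meets $\rho\mathbb D$. So $U_n\supset\rho\mathbb D$ and $\psi_n'(0)\ge\rho$. Since $\varphi_{V_0,0}=\psi_n\circ\varphi_{\widetilde V,0}$, estimate (1) and the uniform continuity of $g$ give
$$|g(V_0)-g(\widetilde V)|\le a_g(\rho)\quad\text{on }E_\eta\setminus B,$$
where $a_g(\rho)\to0$ as $\rho\to1$.

The event $E$ depends only on $V_0$, so Lemma 4(a) gives $\mathbb P(B\cap E)\le q(\rho,2\theta)\mathbb P(E)$. Letting $\eta\to0$ and using (3) and (4),
$$\mathbb E[g(V_0);E]\le\big(a_g(\rho)+2q(\rho,2\theta)\big)\mathbb P(E).$$
Take $\varepsilon_g(\theta)$ to be the infimum of the bracket over $\rho<1-2\theta$. ∎

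**Proof of Theorem 1, "only if".** Fix $z\in Q$ and write $T=T_z$. In this proof $V_z$ is the cell of the CLE $\Gamma$, whether or not it is discovered.

*Step 1: times that announce $T$.* For $s<T$, put $d(s)=\operatorname{dist}(V_z,\mathbb C\setminus O_s)$. This is nonincreasing. It is positive, because at each rational $s<T$ the cell $V_z$ belongs to a CLE in $O_s$.

For $\varepsilon,h>0$, let $\tau$ be the first $s\in h\mathbb Z_{\ge0}$ with $s<T$ and $d(s)\le\varepsilon$. Put $\tau=\infty$ if there is none. Note that $\{\tau=s\}\in\sigma(\mathcal F_s,V_z)$.

Take $\varepsilon_n\to0$. By contiguity we can choose $h_n$ so that the corresponding times satisfy $\mathbb P(T<\infty,\tau_n=\infty)\le2^{-n}$. Since $d>0$, almost surely
$$\tau_n\to T,\qquad\text{and }\tau_n<T\text{ for large }n\text{ if }T<\infty.\tag{5}$$

*Step 2: the law of the discovered cell.* Put
$$K_s=\{w\in\overline{\mathbb D}:\operatorname{dist}(w,\mathbb C\setminus O_s^z)\le\varepsilon\},\qquad K_{-h}=\partial\mathbb D.$$
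These are increasing continua. Fix a grid time $s$ and condition on $\mathcal F_s$, on the event $\{s<T,\ R_z(O_s)\ge\sqrt\varepsilon\}$. The sets
$$A=\partial\mathbb D\cup(\varphi^z_s)^{-1}(K_s),\qquad A'=\partial\mathbb D\cup(\varphi^z_s)^{-1}(K_{s-h})$$
are continua, by boundary bumping. By (2), they lie in $\{|w|\ge1-4\varepsilon^{1/4}\}$. For the CLE pulled back from $O_s^z$, the event $\{\tau=s\}$ is exactly the event $E$ of Lemma 5.

Let $g$ be as in that lemma. Let $Y_t=\mathbf 1_B\mathbf 1\{a<t\le b\}$, with $B\in\mathcal F_a$ and $b<\infty$. Summing over grid times gives
$$\mathbb E\big[Y_\tau\,g((\varphi_\tau^z)^{-1}(V_z));\ \tau<\infty,\ R_z(O_\tau)\ge\sqrt\varepsilon\big]\le\varepsilon_g(4\varepsilon^{1/4}).$$

On $\{T<\infty\}$, put $\xi=(\varphi^z_{T-})^{-1}(V_z)\in\mathcal S_0$. Whenever $\tau_n<\infty$ we have $R_z(O_{\tau_n})\ge R_z(V_z)>0$. So (5), the kernel theorem and dominated convergence give
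$$\mathbb E[Y_Tg(\xi);T<\infty]\le0.$$
By the monotone class theorem, this holds for all bounded predictable $Y\ge0$.

Let $\Lambda$ be the conditional law of $\xi$ given $\mathcal F_{T-}$, on $\{T<\infty\}$. Apply the last inequality to a countable dense set of functions, after subtracting constants and rescaling. We get, almost surely,
$$\Lambda(g)\le\max_xP^x(g)\qquad\text{for all }g\in C(\mathcal S_0).$$
The map $x\mapsto P^x$ is continuous, so the mixtures of the $P^x$ form a compact convex set. By Hahn–Banach, $\Lambda$ belongs to it. Hence $\xi$ is a bubble. Given $\mathcal F_{T-}$ and its root $x_z$, it has law $P^{x_z}$.

Let $\nu^z$ be the compensator of $\mathbf 1\{T_z<\infty\}\delta_{(T_z,x_z)}$. It is carried by $\{t:z\in O_{t-}\}$. We have proved the formula in (B3) for all $Y$ supported on $\{0\in e\}$.

Every cell contains a point of $Q$, and Möbius maps preserve bubbles. So every discovered cell is a bubble in the conformal coordinates of its component.

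*Step 3: no simultaneous discoveries.* Fix $w\in Q$ and $\theta>0$. Let $B_n$ be the event that $\tau_n<\infty$, $w\in O_{\tau_n}$, $V_w\ne V_z$, and $(\varphi^w_{\tau_n})^{-1}(\bar V_w)$ meets $\{|u|\ge1-\theta\}$.

On $\{\tau_n=s\}$, condition on $\mathcal F_s$ and $V_z$, and apply Lemma 4(a) in $O_s$. Summing over $s$ gives $\mathbb P(B_n)\le q(0,\theta)$.

Suppose $V_w\ne V_z$ and $T_w=T_z<\infty$. By contiguity and (5), $\operatorname{dist}(V_w,\mathbb C\setminus O_{\tau_n})\to0$, while $R_w(O_{\tau_n})\ge R_w(V_w)>0$. By (2), $B_n$ then holds for all large $n$. Fatou's lemma bounds the probability of such a tie by $q(0,\theta)$. Let $\theta\to0$.

*Step 4: proof of (B3).* Fix $w\in Q$ and let $I=\{t:w\in O^z_{t-}\}$, a predictable set. For $t\in I$, the map
$$\Phi_t=(\varphi^z_{t-})^{-1}\circ\varphi^w_{t-}$$
is a predictable Möbius map. Put $w_t=\Phi_t(0)$. This change of target is the device used in [WW, Section 4].

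Apply Step 2 at $w$, and then (F3). For $Y$ supported on $\{t\in I,\ w_t\in e\}$, we obtain the formula in (B3) with $\nu^z$ replaced by the measure
$$\nu^{z,w}:=\text{the image of }\mathbf 1_I(t)\,|\Phi_t'(y)|^\alpha\,\nu^w(dt,dy)\text{ under }(t,y)\mapsto(t,\Phi_t(y)).$$

Let $k(t,x)\ge0$ be predictable, and write $x(e)$ for the root of $e$. Both this formula and that of Step 2 apply to
$$Y(t,e)=\frac{\mathbf 1_I(t)\,k(t,x(e))\,\mathbf 1\{0,w_t\in e\}}{\mu^{x(e)}(\{e':0,w_t\in e'\})}.$$
The denominator lies in $(0,1]$ by Lemma 4(b). Comparing the two formulas gives
$$\mathbb E\int k\,d\nu^{z,w}=\mathbb E\int\mathbf 1_Ik\,d\nu^z.$$

So (B3) holds, with the same $\nu^z$, for every $Y$ supported on $\{w\in\varphi^z_{t-}(e)\}$. For general $Y$, enumerate $Q$ and split according to the first point of $Q$ in $\varphi^z_{t-}(e)$.

*Step 5: there is no other growth.* Take $F=R_z(V_z)$. Since the process explores CLE,
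$$M_t=mR_z(O_t)+R_z(V_z)\mathbf 1\{T\le t\}$$
is a bounded martingale. Apart from its jump at $T$, it is nonincreasing. Put
$$J_t=\sum_{s\le t}\Delta_F(\varphi^z_{s-},e^z_s).$$

At $s=T$, the summand equals $M_s-M_{s-}$. Suppose another cell $V\subset O^z_{s-}$ is discovered at time $s$. Then $s\ne T$ by Step 3, and $O_s^z\subset O^z_{s-}\setminus\bar V$. So
$$M_s-M_{s-}\le m\big(R_z(O^z_{s-}\setminus\bar V)-R_z(O_{s-})\big)=\Delta_F(\varphi^z_{s-},e^z_s)\le0.\tag{6}$$

Thus $J$ has bounded total variation, and $J_t-(M_t-M_0)$ is nonnegative and nondecreasing. By (B3) and Lemma 3, its expectation is $0$. So it vanishes identically.

This proves (B2), and shows that the first inequality in (6) is an equality. Choosing $z\in Q$ in the same component as $V$ but outside $\bar V$, the Schwarz lemma gives $O_s^z=O^z_{s-}\setminus\bar V$. With Steps 2 and 3, this proves (B1). ∎

## 6. Proof of Theorem 2

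By Theorem 1, the process is a bubble process.

*The driving measure.* The conformal Markov property makes $T_0$ memoryless, so it is exponential with some rate $c$. The rate is finite because $T_0>0$. It is positive, since otherwise Möbius invariance would give $T_z=\infty$ for all $z\in Q$.

Let $x_z$ be the root of $e^z_{T_z}$. By rotation invariance, $x_0$ has law $\lambda$ and is independent of $T_0$. Given $\mathcal F_t$, on $\{t<T_z\}$, the pair $(T_z-t,x_z)$ has the law of $(T_0,x_0)$. Since $\nu^z$ is the compensator of $\delta_{(T_z,x_z)}$,
$$\nu^z(dt,dx)=c\,\mathbf 1\{t\le T_z\}\,dt\,\lambda(dx).\tag{7}$$

*The value of $\kappa$.* Fix $w\in Q\setminus\{0\}$. Let $I=\{t>0:w\in O^0_{t-}\}$, and for $t\in I$ let $w_t=(\varphi^0_{t-})^{-1}(w)\ne0$. The interval $I$ has positive length by right-continuity. It is contained in $(0,T_0\wedge T_w]$, so $0<\mathbb E|I|<\infty$.

By (F3),
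$$\mu^x(w_t\in e)=\left(\frac{1-|w_t|^2}{|x-w_t|^2}\right)^\alpha.$$
Compute $\mathbb P(T_w\in I)$ from (B3) and (7), first at $w$ and then at $0$. This gives
$$c\,\mathbb E|I|=c\,\mathbb E\int_I\int\left(\frac{1-|w_t|^2}{|x-w_t|^2}\right)^\alpha\lambda(dx)\,dt.$$
The Poisson kernel has mean $1$ and is not constant. If $\alpha>1$, Jensen's inequality makes the inner integral strictly larger than $1$, which is impossible. So $\alpha=1$, that is, $\kappa=4$.

*The joint law of the branches.* Enumerate $Q=\{z_1,z_2,\dots\}$. Let $I_j$ be the predictable set of times at which $O^{z_j}_{t-}$ is nonempty and contains none of $z_1,\dots,z_{j-1}$. Define a point process $N^j$ by using the bubbles $e^{z_j}_t$ on $I_j$, and an auxiliary independent Poisson process of intensity $c\,dt\,\bar\mu$ off $I_j$.

By (7), each $N^j$ has compensator $c\,dt\,\bar\mu$. By (B1), they have no common jump times. Hence they are independent Poisson processes [JS, Theorem II.4.8].

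The branch towards $z_j$ coincides with an earlier branch until $z_j$ is separated from all earlier targets. Its domain at separation is determined by the earlier branches: it is either the kernel of the previous domains, or what the separating bubble leaves. From then on, by (B1), (B2) and Lemma 1(b), the branch is obtained by composing the bubbles of $N^j$ until one contains $0$. This is the construction of the uniform exploration, run at speed $c$. ∎

Contiguity cannot be dropped from Theorem 2. The uniform exploration, time-changed by an independent Poisson process, is still a conformally Markov exploration of $\mathrm{CLE}_4$.

## 7. Proof of Theorem 3

By conformal invariance it suffices to work in $\mathbb D$. Following [K1], let $B_t(V)$ be the closure of the union of the cells within $\mathsf d$-distance $t$ of $V$. Put
$$\mathsf d(V,A)=\inf\{t:B_t(V)\cap A\ne\emptyset\},\qquad T(V)=\mathsf d(V,\partial\mathbb D).$$
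Let $A_t$ be the closure of the union of $\partial\mathbb D$ and the cells with $T(V)\le t$. We use only the following parts of Axioms (I)–(III).

**(M1)** The sets $B_t(V)$ and $A_t$ are connected, and right-continuous in $t$ for the Hausdorff distance. We have $T(V)=\inf\{t:A_t\cap\bar V\ne\emptyset\}$. If $A_t\cap\bar V=\emptyset$, then $T(V)=t+\mathsf d(V,A_t)$.

**(M2)** Let $U$ be a deterministic cell. Let $U^\star$ be $U$ minus the closure of the union of the cells $V$ with $\bar V\not\subset U$. Let $\mathcal G_U$ be generated by these cells and by $(A_t)$ up to its hitting time of $\partial U^\star$. Each component $W$ of $U^\star$ carries a metric $\mathsf d_W$ on its cells. Given $\mathcal G_U$, these cells with $\mathsf d_W$ form a conformal image of a copy of $(\Gamma,\mathsf d)$. The $\mathsf d$-balls and $\mathsf d_W$-balls about a cell $V\subset W$ agree for radii up to $\mathsf d(V,\partial W)$.

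**(M3)** The law of $(\Gamma,\mathsf d)$ is Möbius invariant.

Here the boundary arc in the axioms is the whole circle. If only proper arcs are allowed, use $\partial\mathbb D\setminus\{1\}$. For each $V$, there is at most one point whose removal from the circle changes $T(V)$. So by rotation invariance this a.s. makes no difference.

*Step 1: a contiguous growth process.* Since $\mathsf d$ is a metric, (M1) gives $B_t(V)\to\bar V$ as $t\downarrow0$. Hence $T(V)>0$. By (M1), the regions $O_t=\mathbb D\setminus A_t$ and the cells with $T(V)<\infty$ form a growth process. Moreover $\bar V\subset O_t$ for $t<T(V)$.

If $s\uparrow T(V)<\infty$, then $\mathsf d(V,A_s)=T(V)-s\to0$. Since small balls about $V$ shrink to $\bar V$, we get $\operatorname{dist}(V,A_s)\to0$. So the process is contiguous.

*Step 2: some cell is discovered.* For a cell $W$, let $\mathbf P_W$ be the law of the image of the labelled ensemble $(\Gamma,T)$ under a conformal map $\mathbb D\to W$. It is well defined by (M3).

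Balls are connected and right-continuous, so (M2) has the following consequence. Given $\mathcal G_U$, the cells in a component $W$ of $U^\star$, labelled by
$$T^W(V)=\inf\{s:B_s(V)\not\subset W\},$$
have law $\mathbf P_W$.

For $U=\frac12\mathbb D$ these labels are finite, because any cell outside $U$ is at finite distance from $V$. So $T$ is not a.s. identically infinite.

*Step 3: the Markov property.* First note a continuity property. If cells $W_n$ increase to $W$, then the law under $\mathbf P_{W_n}$ of the cells and labels at finitely many points of $W$ converges to their law under $\mathbf P_W$. To see this, apply the converging maps $\varphi_{W_n,z}$ to a single sample.

Fix $t$ and $z\in Q$. On $\{z\in O_t\}$, put $W=O_t^z$. Let $\mathcal H$ be generated by $(A_s)_{s\le t}$ and the cells not contained in $W$. It contains the history of the growth process up to time $t$.

Choose cells $U_n\uparrow W$ with $z\in U_n$ and $\bar U_n\subset W$. Take them from a fixed countable family, as measurable functions of $W$. Let $W_n$ be the component of $z$ in $U_n^\star$.

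On $\{U_n=U\}$, the set $A_t$ has not reached $\bar U$. So this event belongs to $\mathcal G_U$, and on it $\mathcal H$ is contained in $\mathcal G_U$. By Step 2, given $\mathcal H$ and $W_n$, the cells in $W_n$ labelled by $T^{W_n}$ have law $\mathbf P_{W_n}$.

Every cell meeting $W$ is compactly contained in $W$, and only finitely many cells exceed any given diameter. So the union of the cells meeting a compact subset of $W$ is relatively compact in $W$. It follows that $W_n\uparrow W$. Since balls are compact and connected, for each cell $V\subset W$,
$$T^{W_n}(V)\uparrow\inf\{s:B_s(V)\not\subset W\}=\mathsf d(V,A_t)=T(V)-t.$$

Passing to the limit, given $\mathcal H$, the cells in $W$ labelled by $T-t$ have law $\mathbf P_W$. These labelled cells determine the later evolution in $W$, so the process is conformally Markov. Since $\mathcal H$ contains the cells in all other components, the components of $O_t$ carry conditionally independent CLEs. So the process explores CLE.

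Both properties pass to the usual augmentation of the natural filtration. Indeed $O_s^z\uparrow O_t^z$ as $s\downarrow t$, so the continuity property above and backward martingale convergence apply.

*Step 4: conclusion.* By Theorem 2, $\kappa=4$, and a constant multiple $cT$ of the labels has, jointly with $\Gamma$, the law of the uniform exploration. This is Axiom (IV) for $c\,\mathsf d$. Axioms (I)–(III) are unchanged by the constant, so $c\,\mathsf d$ is a weak geodesic $\mathrm{CLE}_4$ metric coupling.

By [K2], every such coupling is a geodesic $\mathrm{CLE}_4$ metric coupling. By the main theorem of [K3], every geodesic coupling is a.s. equal to one fixed measurable function of $\Gamma$, the $\mathrm{CLE}_4$ metric. ∎
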